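\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}}

\title[Neck pinching for the $L^2$ curvature flow]{On finite time neck pinching for the 4d $L^2$ curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the gradient flow of $\int|\Rm|^2$ in its critical dimension four and prove that it can become singular in finite time. The singularity is a neck pinch on $S^4$. It is modelled on the Riemannian Schwarzschild metric, it is stable among metrics with $O(4)\times\mathbb Z_2$ symmetry, and its radius obeys
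$$\lambda(t)=(c+o(1))\frac{\sqrt{T-t}}{|\log(T-t)|}\quad\text{as }t\to T.$$
It occurs at energies arbitrarily close to $192\pi^2$, whereas every $O(4)$-invariant solution with energy at most $192\pi^2$ is global. Near the neck the flow turns out to be a fourth order Stefan problem, with the scalar curvature as temperature. We transfer to it the melting mechanism analysed by Had\v zi\'c and Rapha\"el \cite{HR}.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
On a closed four-manifold $X$, the $L^2$ curvature flow is
\begin{equation}\label{flow}
\pa_tg=-\operatorname{grad}\F(g),\qquad \F(g)=\int_X|\Rm|^2dV,
\end{equation}
where $|\cdot|$ is the full tensor norm and the gradient is taken in $L^2$. It is a fourth order parabolic system, the Riemannian counterpart of the Yang--Mills and Willmore flows. Dimension four is energy critical: the scaling $g\mapsto c^2g(c^{-4}t)$ preserves both \eqref{flow} and $\F$. A blow up is of type II if it is faster than the self similar rate $|\Rm|\sim(T-t)^{-1/2}$. By the Chern--Gauss--Bonnet formula,
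\begin{equation}\label{cgb}
\F(g)=2\int_X|W|^2dV+\frac13\int_XR^2dV-32\pi^2\chi(X),
\end{equation}
with $W$ the Weyl tensor and $R$ the scalar curvature. The round $S^4$ has energy $64\pi^2$.

\subsection{Cauchy theory}
We use the following known facts.
\begin{itemize}
\item[(C1)] A smooth metric $g_0$ generates a unique smooth solution on a maximal interval $[0,T)$ \cite{S1,Bo,Ko}. In particular, isometries of $g_0$ are preserved.
\item[(C2)] If $|\Rm|\le \mathsf K$ on $X\times[0,t]$, then $|\nabla^j\Rm|\le C_j(\mathsf K+t^{-1/2})^{1+j/2}$ at time $t$, with $C_j$ universal \cite{S4}.
\item[(C3)] If $T<\infty$, then $|\Rm|$ is unbounded on $X\times[0,T)$ \cite{S4}.
\end{itemize}

\subsection{Previous results on singularities}
Streets proved that the flow is global on surfaces \cite{S2} and exhibited finite time singularities in dimensions $n\ge5$ \cite{S5}, where round spheres already shrink to a point. In dimension four the volume is conserved and Einstein metrics are stationary, so this mechanism is absent.

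The four dimensional theory consists of two kinds of results. Under integral pinching assumptions, the flow is global and approaches a spherical space form \cite{S3,Bo}. If a singularity does occur, then it either collapses or produces a complete Bach-flat, scalar-flat bubble \cite{Bo,S4,S6}; see \cite{TV} for the structure of such spaces, and \cite{La} for a recent use of the flow. To our knowledge, it has remained open whether any solution on a closed four-manifold is singular in finite time. For two other fourth order flows, finite time singularities were obtained only recently: surface diffusion \cite{Wh}, and the Calabi flow in complex dimension ten \cite{OA}.

Our approach comes from the melting of an ice disc in the planar Stefan problem. Herrero and Vel\'azquez \cite{HV} discovered the type II melting rates. Had\v zi\'c and Rapha\"el \cite{HR} derived them, with their stability, from the following principle. The ice is a Dirichlet hole of logarithmically small capacity. At the self similar scale it makes the lowest mode of the temperature decay at a rate $1/|\log(\text{size of the hole})|$, and the flux of this mode drives the radius. An energy estimate for higher derivatives controls the rest.

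\subsection{Main results}
View $S^4$ in $\mathbb R^4\times\mathbb R$. We call a metric \emph{symmetric} if it is invariant under $O(4)\times\mathbb Z_2$. The equator $\Sigma$ is then a round three-sphere, and we denote its radius by $\lambda$.

\begin{theorem}[Pinching dynamics]\label{main}
There is a nonempty set $\mathcal O$ of smooth symmetric metrics on $S^4$, open among such metrics in the $C^4$ topology, such that the solution of \eqref{flow} with data $g_0\in\mathcal O$ has $T<\infty$ and the following properties.

\noindent\underline{\em 1. Rate}: for some $\kappa=\kappa(g_0)>0$, as $t\to T$,
\begin{equation}\label{rate}
\lambda^2(t)=\frac{\kappa\,(T-t)}{|\log(T-t)|^2}\left[1+O\big(|\log(T-t)|^{-1/2}\big)\right],\qquad
\max_{S^4}|\Rm|=\frac{2\sqrt6+o(1)}{\lambda^2(t)}.
\end{equation}

\noindent\underline{\em 2. Bubble}: the metrics $\lambda^{-2}(t)g(t)$, based at a point of $\Sigma$, converge smoothly in the pointed sense to the Schwarzschild metric $\cosh^2x\,(dx^2+g_{S^3})$ on $\mathbb R\times S^3$.

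\noindent\underline{\em 3. Concentration of energy}: $R$ stays bounded in $L^q$ for every $q<\infty$, and
\begin{equation}\label{quant}
\lim_{r\to0}\limsup_{t\to T}\Big|\int_{\{\operatorname{dist}_t(\cdot,\Sigma)\le r\}}|\Rm|^2dV-64\pi^2\Big|=0 .
\end{equation}
Moreover, $\mathcal O$ contains metrics with energy arbitrarily close to $192\pi^2$.
\end{theorem}

\noindent{\it Comments on the result.}

\smallskip\noindent{\it 1. The data}. Take any $O(4)$-invariant metric on $S^4$ with $R<0$ at a pole. Joining two copies at this pole by a thin Schwarzschild neck produces an element of $\mathcal O$, see Appendix \ref{data}. The solutions descend to $\mathbb{RP}^4$. Stability under nonsymmetric perturbations is not addressed here.

\smallskip\noindent{\it 2. Other functionals}. The solutions are locally conformally flat. After a constant rescaling of time, they therefore also solve the gradient flow of $\int c_1|W|^2+c_2R^2$ for any $c_1,c_2>0$, and in particular that of $\int|\Ric|^2$.

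\smallskip\noindent{\it 3. The logarithm}. The law for $\lambda^2$ is the one obeyed by the bubble scale in the corotational harmonic heat flow \cite{BHK,RS}. We obtain it from a nonlocal equation of the kind used for that flow by D\'avila, del Pino and Wei \cite{DPW}.

\medskip
The energy level in Theorem \ref{main} is optimal in the rotationally symmetric class. It plays the role that $8\pi$ plays for the Willmore flow \cite{KS,Bl}.

\begin{theorem}[Energy threshold]\label{thr}
Let $g_0$ be a smooth $O(4)$-invariant metric on $S^4$ with $\F(g_0)\le192\pi^2$. Then the solution of \eqref{flow} is global and has uniformly bounded curvature.
\end{theorem}

\subsection*{Notations}
We write $m=\lambda^2$, $L=|\log m|$ and $h=\pa_tg$. Time derivatives are taken at a fixed point of $S^4$. The relation $u\simeq v$ means $u\lesssim v\lesssim u$. The flat Laplacian on radial functions in $\mathbb R^4$ is $\Delta_0=\pa_r^2+\frac3r\pa_r$.

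\subsection{Strategy of the proof}
The following discussion is formal.

\step{1} The Stefan structure. The scalar curvature solves
$$\pa_tR+2\Delta^2R=-\langle\Ric,h\rangle .$$
For a thin Schwarzschild neck, the right hand side is close to a point source proportional to $\dot m$. The fundamental solution of $\Delta^2$ in $\mathbb R^4$ is a logarithm, and near the neck one finds
$$R\approx\tfrac38\,\dot m\,\log(r/\lambda).$$
So $R$ vanishes at the scale of the hole, and its flux is the rate of change of $\lambda^2$. These are the two boundary conditions of the planar Stefan problem. Negative scalar curvature melts the neck.

\step{2} Modulation equations. Let $\tau=|\log(T-t)|$, and let $-\frac3{32}b$ be the value of $R$ at the self similar scale $(T-t)^{1/4}$. If $m\approx T-t$ up to logarithms, step 1 gives $\dot m\approx-b/\tau$. As in \cite{HR}, the hole damps the lowest mode at a logarithmic rate, here $b_\tau\approx-b/\tau$. Hence $b\approx\kappa/\tau$ and $\dot m\approx-\kappa/\tau^2$.

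The diagonalisation in a Gaussian space used in \cite{HR} is not available for a fourth order operator. We define $b$ instead by testing $R$ against the backward biharmonic heat kernel. This leads to an equation with memory, which we solve on successive dyadic ranges of $m$.

\step{3} Energy estimate. All errors are controlled by $\sup_t\|h\|_{L^2}^2+\int\|R_t\|_{L^2}^2dt$. The energy identity for this quantity contains one critical term, of size $|\dot m|^3/m$. The modulation equations show that its time integral is small.

\subsection{Plan of the paper}
Section \ref{s2} contains the reduced equations and the linear analysis of the neck. Section \ref{s3} proves Theorem \ref{main} by a bootstrap argument, and section \ref{s4} proves Theorem \ref{thr}. The initial data are built in Appendix \ref{data}.

\section{Analysis of the neck}\label{s2}

\subsection{Reduced equations}
Away from the poles, an $O(4)$-invariant metric on $S^4$ reads
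$$g=ds^2+\psi^2g_{S^3}=\psi^2(dx^2+g_{S^3}),\qquad p:=\psi_s=\psi_x/\psi .$$
The poles lie at $x=\pm\infty$, where $p=\mp1$. The radial and tangential sectional curvatures are $K_1=-\psi_{ss}/\psi$ and $K_2=(1-p^2)/\psi^2$, and
$$R=6(K_1+K_2),\qquad|\Rm|^2=12(K_1^2+K_2^2).$$
With the Hawking mass $M=\psi^2(1-p^2)$, we get
\begin{equation}\label{ric}
p_x=1-p^2-\tfrac16\psi^2R,\qquad M_s=\tfrac13Rp\,\psi^3 .
\end{equation}
For a symmetric metric we put $\Sigma$ at $s=x=0$. Invariant functions are then even in $x$, and $p=0$, $M=m$ on $\Sigma$.

Since $W=0$, the first term in \eqref{cgb} has zero gradient, and \eqref{flow} becomes
\begin{equation}\label{h}
h=-\tfrac23\Big(\nabla^2R-\Delta R\,g-R\big(\Ric-\tfrac R4g\big)\Big).
\end{equation}
Invariance of $\F$ under diffeomorphisms gives $\dv h=0$. We write
$$h=2\alpha\,ds^2+2\beta\,\psi^2g_{S^3},\qquad Q=\Delta R,\qquad G=\psi^2(\beta-\alpha),\qquad J=\psi^2Q_x .$$

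\begin{lemma}[Structure equations]
We have $\pa_t\psi=\beta\psi$, $\pa_tdV=Q\,dV$, and
\begin{align}
&\alpha+3\beta=Q,\qquad\psi^2\alpha=pR_x-(1-p^2)R+\tfrac1{12}\psi^2R^2,\label{al}\\
&R_t=-2\Delta Q-\langle\Ric,h\rangle,\qquad\langle\Ric,h\rangle=6K_2(\beta-\alpha)+R(\alpha+\beta),\label{Rt}\\
&G_x=-2pG+\tfrac13J,\qquad J_x=-3(1-p^2)G-\tfrac12\psi^4\big(R_t+R(\alpha+\beta)\big),\label{GJ}\\
&\psi^2|h|\lesssim\psi^2|Q|+|G|,\qquad\psi^3|\nabla h|\lesssim|J|+|pG|.\label{hGJ}
\end{align}
For a symmetric solution, at every $x\ge0$,
\begin{equation}\label{mass}
\dot m=2\beta M-\tfrac23pJ-\tfrac13\int_0^x\Big[\psi^4p\,(R_t+RQ)+\tfrac13\psi^2RJ\Big]dx'.
\end{equation}
\end{lemma}

\begin{proof}
The trace and the radial component of \eqref{h} give \eqref{al}. The variation formula $R_t=\dv\dv h-\Delta\tr h-\langle\Ric,h\rangle$ gives \eqref{Rt}, because $\Ric$ has eigenvalues $3K_1$ (once) and $K_1+2K_2$ (three times).

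The condition $\dv h=0$ reads $\psi^2\alpha_x=3pG$. Together with $Q=4\alpha+3(\beta-\alpha)$, this gives the first equation in \eqref{GJ} and $\psi^2\beta_x=\frac13J-pG$. The second equation is \eqref{Rt}, since $J_x=\psi^4\Delta Q$. The bounds \eqref{hGJ} follow from $|\nabla h|\lesssim|\alpha_s|+|\beta_s|+|p(\beta-\alpha)|/\psi$.

Finally, $\pa_tp=(\beta\psi)_s-\alpha p=J/(3\psi^2)$, so $\pa_tM=2\beta M-\frac23pJ$. Differentiating $M=m+\frac13\int_0^sRp\,\psi^3ds'$ in time yields \eqref{mass}.
\end{proof}

\subsection{Regions of small scalar curvature}

\begin{lemma}\label{riccati}
There is a universal $\eta>0$ such that for any symmetric metric:

\noindent{\rm(i)} if $\int_0^{x_1}R^2\psi^4dx\le2\eta^2$, then on $[0,x_1]$,
$$|p-\tanh x|\le\tfrac1{10},\qquad|p-\tanh x|\lesssim\int_0^xe^{x'-x}\psi^2|R|\,dx';$$
{\rm(ii)} if $\int_{x_2}^\infty R^2\psi^4dx\le2\eta^2$, then on $[x_2,\infty)$,
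$$|p+1|\le\tfrac1{10},\qquad|p+1|\lesssim\int_x^\infty e^{x-x'}\psi^2|R|\,dx'.$$
\end{lemma}

\begin{proof}
By \eqref{ric}, $u=p-\tanh x$ solves $u_x=-(p+\tanh x)u-\frac16\psi^2R$ with $u(0)=0$. As long as $|u|\le\frac1{10}$, we have $p+\tanh x\ge-1$, and $p+\tanh x\ge1$ for $x\ge1$. This gives the integral bound. By Cauchy--Schwarz that bound is $O(\eta)$, and (i) follows by continuity. For (ii), $u=p+1$ solves $u_x=(2-u)u-\frac16\psi^2R$ and vanishes at $+\infty$. We argue in the same way backwards from the pole.
\end{proof}

\subsection{The linear system on the Schwarzschild neck}
For $p=\tanh x$ and $R\equiv0$, the system \eqref{GJ} becomes
\begin{equation}\label{model}
G_x=-2\tanh x\,G+\tfrac13J,\qquad J_x=-3\sech^2x\,G .
\end{equation}
The next lemma shows that its even solution carries a nonzero flux. This is why the neck acts as a hole.

\begin{lemma}[Nondegeneracy of the flux]\label{flux}
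The propagator of \eqref{model} from $x'$ to $x$ is bounded uniformly in $0\le x'\le x$. The solution $(\bar G,\bar J)$ with data $(1,0)$ at $x=0$ satisfies $\bar J=\bar J_\infty+O(e^{-2x})$ with $\bar J_\infty\ne0$.
\end{lemma}

\begin{proof}
The coefficients converge at the rate $e^{-2x}$ to a matrix with eigenvalues $0$ and $-2$. Gronwall's lemma gives the first claim, and then $\bar J_x=O(e^{-2x})$. The first equation now shows that $\bar G\to\bar J_\infty/6$.

In the variable $y=\tanh x$, the function $\Gamma=\cosh^2x\,\bar G$ solves
$$(1-y^2)\Gamma''-4y\Gamma'+\Gamma=0,\qquad\Gamma(0)=1,\quad\Gamma'(0)=0.$$
Hence $\Gamma=\sum c_ny^{2n}$, with $c_0=1$ and $c_{n+1}=c_n\big(1-\frac3{(2n+1)(2n+2)}\big)$. The infinite product converges and none of its factors vanishes, so $c_n\to c_\infty\ne0$. By Abel's theorem, $\bar G=(1-y^2)\Gamma\to c_\infty$.
\end{proof}

\section{The finite time pinching regime}\label{s3}

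In this section all metrics are symmetric, and we work on the hemisphere $\{x\ge0\}$. An integral with no differential is taken against $\psi^3ds=\psi^4dx$, and $\|\cdot\|$ is the corresponding $L^2$ norm. Thus $\int_{S^4}f\,dV=4\pi^2\int f$. We set
$$\D=\|h\|^2,\qquad\Theta=1+\|R_t\|,\qquad\ell=2+|\log\psi| .$$

\subsection{Initialisation and bootstrap}
Fix $a>0$, $0<r_0<1$ and $C_0>1$. Implicit constants depend only on these three numbers unless stated otherwise, and $m_*>0$ is chosen small in terms of them.

We say that $g_0$ is \emph{prepared} if $m_0:=m(0)<m_*$ and two orbits divide the hemisphere into a neck $\cN=\{0\le x\le x_1\}$, a body $\cB=\{x_1\le x\le x_2\}$ and a cap $\cC=\{x\ge x_2\}$ such that:
\begin{itemize}
\item[(P1)] the values of $\psi$ on $\cB$, and the $s$-length of $\cB$, lie in $(r_0,C_0)$;
\item[(P2)] $\int_{\cN\cup\cC}R^2<\eta^2$ and $\|R\|^2+\D<C_0$, with $h$ given by \eqref{h};
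\item[(P3)] $|R+a|<C_0\psi$ at the points of $\cN$ where $\psi\ge m_0^{3/8}$.
\end{itemize}
These conditions are open in $C^4$. We let $\mathcal O$ be the set of metrics that are prepared for some $(a,r_0,C_0)$. The three regions are fixed subsets of $S^4$, so $x_1$ and $x_2$ depend on time.

Let $T^*\le\min(T,m_0^{1/2})$ be the largest time such that on $[0,T^*)$,
\begin{equation}\label{boot}
\begin{gathered}
\tfrac12g_0\le g\le2g_0\ \text{ on }\cB,\qquad\int_{\cN\cup\cC}R^2\le2\eta^2,\qquad m\le3m_0,\\
\D(t)+\int_0^t\|R_t\|^2dt'\le2C_0 .
\end{gathered}
\end{equation}

\begin{proposition}[Bootstrap]\label{bootprop}
For prepared data, $T^*=T\lesssim m_0|\log m_0|$.
\end{proposition}

Until the end of the proof of this proposition we assume $t<T^*$. We shall use freely that $\int_0^{T^*}\Theta^2dt\lesssim1$, and that $\|R\|\lesssim1$ since the energy decreases.

\subsection{Geometry of the solution}

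\begin{lemma}\label{geom}
We have $\psi+|p|+|R_x|\lesssim1$ and $|R|\lesssim\ell$. On $\cB\cup\cC$, $|\Rm|\lesssim\ell$. On $\cN$,
\begin{equation}\label{neck}
\begin{gathered}
p=\tanh x+O(\psi^2\ell),\qquad\psi=\lambda\cosh x\;e^{O(\psi^2\ell)},\\
K_2=m\psi^{-4}+O(\ell),\qquad K_1=-m\psi^{-4}+O(\ell).
\end{gathered}
\end{equation}
In particular, $\psi\simeq\lambda e^x$ on $\cN$, $x_1\simeq L$, and $|\Rm|\lesssim\psi^{-2}$ everywhere.
\end{lemma}

\begin{proof}
On $\cB$, both $\psi$ and the $x$-length are $\simeq1$. Lemma \ref{riccati} applies on $\cN$ and $\cC$. It shows that $\psi$ decays exponentially in the $x$-distance from $\cB$, and that this distance is $\lesssim\ell$. It also shows that for $c>0$ and $k\ge0$,
\begin{equation}\label{sum}
\int_0^x\psi^c\ell^kdx'\lesssim\psi^c\ell^k\ \text{ on }\cN,\qquad\int_x^\infty\psi^c\ell^kdx'\lesssim\psi^c\ell^k\ \text{ on }\cB\cup\cC .
\end{equation}
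Integrating $p_x\le1+\psi^2|R|$ from $x_1$ and from $x_2$ bounds $p$ on $\cB$ from above and from below.

Next we integrate $(\psi^2R_x)_x=\psi^4Q$, from $\Sigma$ on $\cN$ and from the pole on $\cB\cup\cC$. By \eqref{sum} and Cauchy--Schwarz, $|R_x|\lesssim\|Q\|\lesssim1$. As $\|R\|\lesssim1$, it follows that $|R|\lesssim1$ on $\cB$ and $|R|\lesssim\ell$ everywhere.

Lemma \ref{riccati} now gives $p=\tanh x+O(\psi^2\ell)$ on $\cN$ and $p=-1+O(\psi^2\ell)$ on $\cC$. The remaining claims follow from $(\log\psi)_x=p$, $K_2=(1-p^2)/\psi^2$ and $K_1=R/6-K_2$.
\end{proof}

\subsection{Extraction of the Stefan conditions}
We define the flux through the neck by
$$\nu(t)=-2\int_0^{x_1}\sech^2x\;G\,dx .$$
Since $\int_0^\infty G^2dx\lesssim\D$, we have $|\nu|\lesssim1$. We also set
$$\omega=\psi^2\ell^3\Theta,\qquad\varrho=m^{1/4}+m^{3/5}\Theta .$$

\begin{lemma}[Boundary conditions]\label{inner}
On the whole hemisphere,
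\begin{equation}\label{Z}
Z:=\psi^2|h|+\psi^3|\nabla h|\lesssim|\nu|\mathbf 1_{\cN}+\omega .
\end{equation}
On $\cN$,
\begin{equation}\label{logR}
|R_x|+\big|R+\tfrac38\nu x\big|\lesssim|\nu|+\omega .
\end{equation}
Finally,
\begin{equation}\label{stefan}
|\dot m+\nu|\lesssim\varrho .
\end{equation}
\end{lemma}

\begin{proof}
\step{1} Body and cap. Here $|J_x|\lesssim\psi^4(|R_t|+\ell|h|)$ and $(\psi^2G)_x=\frac13\psi^2J$. Both $J$ and $\psi^2G$ vanish at the pole, so \eqref{sum} gives $|J|+|G|\lesssim\psi^2\ell\Theta$. Hence $|Q_x|\lesssim\ell\Theta$. Since $\|Q\|\lesssim1$, we get $|Q|\lesssim\ell^2\Theta$. By \eqref{hGJ}, this proves \eqref{Z} on $\cB\cup\cC$.

\step{2} The flux. By \eqref{neck}, the system \eqref{GJ} on $\cN$ is \eqref{model} with a forcing term of size $\psi^4(|R_t|+\ell|h|)$. The integral of this term over $[0,x]$ is $\lesssim\psi^2\ell\Theta$. Since $J(0)=0$, Lemma \ref{flux} gives
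$$(G,J)=G(0)\,(\bar G,\bar J)+O(\psi^2\ell\Theta).$$
We insert this in the definition of $\nu$. Using $\psi^2\sech^2x\simeq m$, we obtain
$$\nu=\tfrac23\bar J(x_1)G(0)+O(mL^2\Theta).$$
Now $\bar J(x_1)=\bar J_\infty+O(m)$ and $\bar J_\infty\ne0$, so $\bar J_\infty G(0)=\frac32\nu+O(mL^2\Theta)$. As $mL^2\lesssim\psi^2\ell^2$ on $\cN$, we conclude that
\begin{equation}\label{Jest}
|G|\lesssim|\nu|+\psi^2\ell^2\Theta,\qquad J=\tfrac32\nu+O\big(|\nu|e^{-2x}+\psi^2\ell^2\Theta\big).
\end{equation}

\step{3} The scalar curvature. On $\cN$ we have $1-p=O(e^{-2x}+\psi^2\ell)$ and $(\psi^{\pm2})_x=\pm2p\psi^{\pm2}$. Therefore
$$\int_x^{x_1}\frac{dx'}{\psi^2}=\frac1{2\psi^2}+O\Big(\frac{e^{-2x}}{\psi^2}+\ell^2\Big),\qquad
\int_0^x\psi^2dx'=\frac{\psi^2}2+O\big(m(1+x)+\psi^4\ell\big).$$
We integrate $Q_x=J/\psi^2$ from $x_1$, where $|Q|\lesssim\Theta$ by step 1, and then $(\psi^2R_x)_x=\psi^4Q$ from $0$. This gives
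$$\psi^2Q=-\tfrac34\nu+O\big(|\nu|e^{-2x}+\omega\big),\qquad R_x=-\tfrac38\nu+O\big(|\nu|(1+x)e^{-2x}+\omega\big).$$
With \eqref{hGJ} and \eqref{Jest}, we obtain \eqref{Z} on $\cN$. On $\Sigma$, \eqref{al} reads $m\alpha=-R(1-mR/12)$, and $m|R|\lesssim mL$ is small. Thus $|R(0)|\lesssim|\nu|+mL^3\Theta$, and integrating $R_x$ yields \eqref{logR}.

\step{4} The law for $m$. We evaluate \eqref{mass} at a point of $\cN$ where $\psi^2=m^{3/4}$. There $e^{-2x}\simeq m^{1/4}$, $p=1+O(m^{1/4})$ and $|M|\lesssim m$. By \eqref{Z}, $|\beta M|\lesssim m^{1/4}+mL^3\Theta$. By \eqref{Jest}, $\frac23pJ=\nu+O(m^{1/4}+m^{3/4}L^2\Theta)$. Since $|J|\lesssim\Theta$ on $\cN$, the integral in \eqref{mass} is $O(m^{3/4}L\Theta)$. This proves \eqref{stefan}.
\end{proof}

\subsection{The lowest mode}
Let $\Phi(r,\theta)=\theta^{-1}\phi(r\theta^{-1/4})$ be the fundamental solution of $\pa_\theta+2\Delta_0^2$ on $\mathbb R^4$, normalised by $\int_0^\infty\Phi\,r^3dr=1$. Then $\phi$ is a radial Schwartz function, and Fourier inversion gives
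$$\phi(0)=\frac{(2\pi^2)^2}{(2\pi)^4}\int_0^\infty e^{-2k^4}k^3dk=\frac1{32}.$$
Fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,r_0/4]$ and $\chi=0$ on $[r_0/2,\infty)$. Let $\varphi=\chi\Phi(\cdot,\theta)$. We evaluate $\varphi$ and its derivatives at $r=\psi$ on $\cN$, and extend them by zero. This gives smooth functions, because $\psi\ge r_0/\sqrt2$ on $\cB$. For $0<\theta\le\frac12$ we define
$$b(t,\theta)=-\frac{32}3\int R\varphi,\qquad b_*=\frac{32}3a .$$

\begin{lemma}\label{mode}
If $m(t)\le4\theta^{4/5}$, then
\begin{equation}\label{bt}
(\pa_t-\pa_\theta)b=-\frac{\nu(t)}\theta+\E(t,\theta),\qquad|\E|+\theta|\pa_\theta\E|\lesssim\theta^{-3/4}.
\end{equation}
If $m_0\le4\theta^{4/5}$, then
\begin{equation}\label{b0}
|b(0,\theta)-b_*|+\theta|\pa_\theta b(0,\theta)|\lesssim\theta^{1/6}.
\end{equation}
If $\frac12m(t)\le\theta^{4/5}\le2m(t)$, then
\begin{equation}\label{match}
b(t,\theta)=\tfrac34L\,\nu+O(|\nu|+\varrho).
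\end{equation}
\end{lemma}

\begin{proof}
Let $w=(1+\psi\theta^{-1/4})^{-20}$. As a function on $\mathbb R^4$, $\varphi$ satisfies $|D^j\varphi|\lesssim\theta^{-1-j/4}w$, and so does $\theta\pa_\theta\varphi$. Since $\psi\simeq\lambda e^x$,
\begin{equation}\label{wint}
\int_0^{x_1}\psi^c\ell^kw\,dx\lesssim\theta^{c/4}|\log\theta|^k\qquad(0<c\le8).
\end{equation}

\step{1} Proof of \eqref{bt}. For a function $u$ of $\psi$, set
$$Pu:=\Delta u-\Delta_0u=-(1-p^2)\Delta_0u-K_1\psi u'.$$
By \eqref{neck}, $|Pu|\lesssim(m\psi^{-2}+\psi^2\ell)|D^2u|$. We use \eqref{Rt}, $\pa_\theta\Phi=-2\Delta_0^2\Phi$ and $\int R\,\Delta(\Delta_0\varphi)=\int Q\Delta_0\varphi$ to compute
\begin{align*}
(\pa_t-\pa_\theta)\int R\varphi={}&-\int\langle\Ric,h\rangle\varphi-2\int Q\,P\varphi-2\int R\,P\Delta_0\varphi\\
&+\int R\,(Q\varphi+\beta\psi\varphi')+2\int R\,(\chi\Delta_0^2\Phi-\Delta_0^2\varphi).
\end{align*}
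The last integral is $O(1)$, as it is supported where $\psi\ge r_0/4$. By \eqref{wint} and $\|h\|\lesssim1$,
\begin{align*}
\int|Q\,P\varphi|&\lesssim mL^{1/2}\theta^{-3/2}+\theta^{-1/2}|\log\theta|,\\
\int|R\,P\Delta_0\varphi|&\lesssim m\,\theta^{-3/2}|\log\theta|+\theta^{-1/2}|\log\theta|^2,\\
\int\ell\,|h|\,(|\varphi|+\psi|\varphi'|)&\lesssim\theta^{-1/2}|\log\theta| .
\end{align*}
It remains to treat the source term. By \eqref{Rt} and \eqref{neck},
$$\psi^4\langle\Ric,h\rangle=6\sech^2x\,G+O(\psi^4\ell|h|).$$
The error is covered by the third bound above. Since $|\varphi-\frac1{32\theta}|\lesssim\psi^2\theta^{-3/2}$,
$$-6\int_0^{x_1}\sech^2x\;G\varphi\,dx=\frac{3\nu}{32\theta}+O\big(mL^{1/2}\theta^{-3/2}\big).$$
For $m\le4\theta^{4/5}$, every error is $O(\theta^{-7/10}|\log\theta|^2)$, hence $O(\theta^{-3/4})$. The errors depend on $\theta$ only through the kernel, so the same bounds hold after applying $\theta\pa_\theta$.

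\step{2} Proof of \eqref{b0}. We have $\int p\varphi=\int_\lambda^\infty\varphi\,r^3dr$ and $|1-p|\lesssim m\psi^{-2}+\psi^2\ell$. Hence, for $m\le4\theta^{4/5}$,
\begin{equation}\label{one}
\Big|\int\varphi-1\Big|+\Big|\theta\pa_\theta\int\varphi\Big|\lesssim\frac{m^2}\theta+\frac m{\theta^{1/2}}+\theta^{1/2}|\log\theta|\lesssim\theta^{3/10}.
\end{equation}
At $t=0$, (P3) gives $|R+a|\lesssim\psi+\ell\,\mathbf 1_{\{\psi\le m_0^{3/8}\}}$ on $\cN$. The integral of this against $|\varphi|+\theta|\pa_\theta\varphi|$ is $\lesssim\theta^{1/4}+m_0^{3/2}|\log m_0|\,\theta^{-1}\lesssim\theta^{1/6}$.

\step{3} Proof of \eqref{match}. On $\cN$,
$$x=\tfrac14\log(\theta/m^2)+O\big(1+|\log(\psi\theta^{-1/4})|\big).$$
Hence \eqref{logR}, \eqref{wint} and \eqref{one} give
$$b=\nu\log(\theta/m^2)+O(|\nu|+\theta^{1/2}L^3\Theta).$$
Finally, $\log(\theta/m^2)=\frac34L+O(1)$ and $\theta^{1/2}L^3\lesssim m^{3/5}$.
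\end{proof}

From now on the letter $s$ denotes a time variable. We call a pair $(t,\vartheta)$ \emph{admissible} if $t<\vartheta\le\frac12$ and $m(s)\le4(\vartheta-s)^{4/5}$ for all $s\in[0,t]$. Integrating \eqref{bt} gives the equation with memory
\begin{equation}\label{memory}
\begin{gathered}
b(t,\vartheta-t)=A(t,\vartheta)-\int_0^t\frac{\nu(s)}{\vartheta-s}\,ds,\\
A(t,\vartheta):=b(0,\vartheta)+\int_0^t\E(s,\vartheta-s)\,ds .
\end{gathered}
\end{equation}
For two admissible pairs with $t\le t'$, and with $d=\max(\vartheta,\vartheta')-t$, we have
\begin{equation}\label{holder}
|A(t,\vartheta)-A(t',\vartheta')|\lesssim d^{1/6}.
\end{equation}
Indeed, \eqref{b0} handles $b(0,\cdot)$. The times $s\in[t,t']$ contribute $O(d^{1/4})$. For $s<t$, the two integrands differ by at most $C\min\{(t-s)^{-3/4},d(t-s)^{-7/4}\}$, whose integral is again $O(d^{1/4})$.

\subsection{Modulation equations}
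Let
$$m_k=2^{-k}m_0,\qquad L_k=|\log m_k|,\qquad\epsilon_k=L_k^{-1/2},$$
and let $t_k$ be the first time at which $m=m_k$. Put $\kappa_{-1}=b_*L_0$. As long as $t_k<T^*$, we define recursively
$$d_k=\frac{m_kL_k^2}{\kappa_{k-1}},\quad\vartheta_k=t_k+d_k,\quad b_k=b(t_k,d_k),\quad\nu_k=\frac{b_k}{L_k},\quad\kappa_k=L_kb_k .$$
Here $\nu_k$ is the speed predicted at time $t_k$, and $\vartheta_k$ is the predicted singular time. Let $I_k=[t_k,t_{k+1}]$ if $t_{k+1}<T^*$, and $I_k=[t_k,T^*)$ otherwise.

\begin{proposition}[Modulation equations]\label{mod}
Whenever $t_k<T^*$,
\begin{align}
&|\kappa_k/\kappa_{k-1}-1|\le L_k^{-5/4},\label{m1}\\
&|I_k|\le d_k,\qquad\|\nu-\nu_k\|_{L^2(I_k)}\le\epsilon_k\nu_kd_k^{1/2},\label{m2}\\
&|m(t)-m_k+\nu_k(t-t_k)|\le\epsilon_km_k\quad\text{on }I_k.\label{m3}
\end{align}
Moreover, the left hand side of \eqref{m1} is $O(L_k^{-3/2})$.
\end{proposition}

\begin{proof}
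For $k=0$, the claims on $\kappa_0$ follow from \eqref{b0}. We assume \eqref{m1} for all indices $j\le k$, and \eqref{m2}, \eqref{m3} for $j<k$. No constant below depends on $k$.

\step{1} Control of the past. Since $\sum_jL_j^{-5/4}\lesssim L_0^{-1/4}$, we have $\kappa_j\simeq L_0$. Hence, for $j\le k$,
\begin{equation}\label{sizes}
\nu_j\simeq\frac{L_0}{L_j^2},\qquad m_jL_j\lesssim d_j\lesssim m_jL_j^2,\qquad\nu_jd_j=m_j\big(1+O(L_j^{-1})\big).
\end{equation}
For $j<k$, \eqref{m3} gives $|I_j|=\frac12d_j(1+O(\epsilon_j))\ge m_j$, and $m\le2m_j$ on $I_j$. In particular $\vartheta_k-s\gtrsim d_j$ for $s\in I_j$. We also have
$$\nu_j/\nu_k\lesssim(1+k-j)^2,\qquad d_k/d_j\lesssim2^{j-k}(1+k-j)^2 .$$
Summing over $j$ and using \eqref{m2}, we find
\begin{equation}\label{past}
\int_0^{t_k}\frac{\nu^2\,ds}{(\vartheta_k-s)^2}\lesssim\frac{\nu_k^2}{d_k},\qquad
\int_0^{t_k}\frac{|\nu|\,ds}{(\vartheta_k-s)^2}\lesssim\frac{\nu_k}{d_k}.
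\end{equation}

\step{2} The current interval. Let $I$ be the largest interval starting at $t_k$ on which $t<T^*$, $t\le\vartheta_k$ and $m_k/2\le m\le2m_k$. Let $\theta=m_k^{5/4}$.

Every pair $(t,\vartheta)$ with $t\in I$ and $t+\theta\le\vartheta\le\frac12$ is admissible. Indeed, for $s\in I_{k-1}\cup I$ we have $m(s)\le4m_k=4\theta^{4/5}$. For $s\in I_j$ with $j\le k-2$, we have $m(s)\le4m_{j+1}\le4|I_{j+1}|\le4(\vartheta-s)$.

We subtract the identities \eqref{memory} for $(t,t+\theta)$ and $(t_k,\vartheta_k)$. By \eqref{match} and \eqref{holder}, for $t\in I$,
\begin{equation}\label{volt}
\tfrac34L_k\nu(t)+\int_{t_k}^t\frac{\nu(s)\,ds}{t+\theta-s}=b_k+H(t)+O\big(|\nu(t)|+\varrho(t)+d_k^{1/6}\big),
\end{equation}
where
$$H(t)=\int_0^{t_k}\nu(s)\Big[\frac1{\vartheta_k-s}-\frac1{t+\theta-s}\Big]ds .$$
The bracket is bounded by $d_k/[(\vartheta_k-s)(t-s)]$. Hilbert's inequality and \eqref{past} therefore give $\|H\|_{L^2(I)}\lesssim\nu_kd_k^{1/2}$. Moreover, since $d_k\ge m_k$,
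\begin{equation}\label{rho}
\|\varrho+d_k^{1/6}\|_{L^2(I)}\lesssim m_k^{1/10}d_k^{1/2}\le L_k^{-1}\nu_kd_k^{1/2}.
\end{equation}
Replacing $\nu$ by the constant $\nu_k$ on the left of \eqref{volt} produces
$$b_k+\nu_k\log\frac{t-t_k+\theta}{m_k}.$$
The logarithm has $L^2(I)$ norm $O(d_k^{1/2}\log L_k)$. By Young's inequality, the convolution in \eqref{volt} has norm at most $\log(1+d_k/\theta)\le\frac14L_k+C\log L_k$ on $L^2(I)$. It is thus dominated by the local term $\frac34L_k$, and
$$\|\nu-\nu_k\|_{L^2(I)}\lesssim\frac{\log L_k}{L_k}\,\nu_kd_k^{1/2}.$$
By \eqref{stefan} and \eqref{rho}, it follows that on $I$,
$$m(t)=m_k-\nu_k(t-t_k)+O\Big(\frac{\log L_k}{L_k}\,m_k\Big).$$
Hence $m$ does not reach $2m_k$ on $I$. Since $\nu_kd_k=m_k(1+O(L_k^{-1}))$, it also cannot stay above $m_k/2$ until $\vartheta_k$. So $I_k\subset I$, and \eqref{m2}, \eqref{m3} hold at rank $k$.

\step{3} Decay of the mode. Suppose that $t_{k+1}<T^*$. Both $|I_k|$ and $d_{k+1}$ equal $\frac12d_k(1+O(\epsilon_k))$, so $\vartheta_{k+1}-\vartheta_k=O(\epsilon_kd_k)$. By \eqref{memory} and \eqref{holder},
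$$b_{k+1}-b_k=-\int_{I_k}\frac{\nu\,ds}{\vartheta_{k+1}-s}+\int_0^{t_k}\frac{(\vartheta_{k+1}-\vartheta_k)\,\nu\,ds}{(\vartheta_k-s)(\vartheta_{k+1}-s)}+O(d_k^{1/6}).$$
The first integral is $\nu_k(\log2+O(\epsilon_k))$ by \eqref{m2}. The second is $O(\epsilon_k\nu_k)$ by \eqref{past}. Thus
$$b_{k+1}=b_k\Big(1-\frac{\log2}{L_k}+O(L_k^{-3/2})\Big).$$
As $L_{k+1}=L_k+\log2$, this gives $\kappa_{k+1}/\kappa_k=1+O(L_k^{-3/2})$. For $m_*$ small we obtain \eqref{m1} at rank $k+1$.
\end{proof}

The intervals $I_k$ cover $[0,T^*)$. This is clear if there are finitely many. Otherwise $m(t_k)\to0$, which forces $t_k\to T=T^*$.

\subsection{Energy bound}

\begin{proposition}[Energy bound]\label{energy}
On $[0,T^*)$,
$$\frac{d\D}{dt}+\|R_t\|^2\le C\Big(1+\frac{|\nu|^3}m\Big).$$
\end{proposition}

\begin{proof}
\step{1} The energy identity. We write $*$ for contractions with universal coefficients, and $E=\Ric-\frac R4g$. Differentiating \eqref{h} gives
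$$\pa_th=-\tfrac23\big(\nabla^2R_t-\Delta R_t\,g-R_tE\big)+\nabla h*\nabla R+h*\nabla^2R+R\,(\nabla^2h+\Rm*h),$$
with contractions understood in the last term. Also $|\nabla^2R|\lesssim|h|+|R||\Rm|$ by \eqref{h}. By the variation formula for $R$,
$$\int\big\langle h,\nabla^2R_t-\Delta R_t\,g-R_tE\big\rangle=\int R_t\big(R_t+\tfrac R4\tr h\big).$$
We integrate the term containing $\nabla^2h$ by parts once and obtain
\begin{align*}
\frac{d\D}{dt}+\frac43\|R_t\|^2\lesssim\int\Big(&|R||R_t||h|+|\nabla R||h||\nabla h|+|R||\nabla h|^2\\
&+|R||\Rm||h|^2+|h|^3\Big).
\end{align*}
Let $Y=|R|+|R_x|+\psi^2|h|$, and let $Z$ be as in \eqref{Z}. Using Young's inequality on the first term and $|\Rm|\lesssim\psi^{-2}$, we get
\begin{equation}\label{en1}
\frac{d\D}{dt}+\frac54\|R_t\|^2\lesssim\int_0^\infty YZ^2\psi^{-2}dx .
\end{equation}

\step{2} The thin regions. Let $r<r_0/2$ be a small constant, to be fixed before $m_*$. Let $U$ be the $x$-interval between the first and the last point where $\psi=r$. Outside $U$ we have $\psi\le r$.

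Since $Y\lesssim\ell+\psi^2|h|$, Cauchy--Schwarz and \eqref{sum} give
$$\int_{U^c}Y\omega^2\psi^{-2}dx=\Theta^2\int_{U^c}Y\psi^2\ell^6dx\lesssim r\,\Theta^2 .$$
On $\cN$, Lemma \ref{inner} gives $Y\lesssim|\nu|(1+x)+\omega$. Therefore
$$\nu^2\int_0^{x_1}Y\psi^{-2}dx\lesssim\frac{|\nu|^3}m+\nu^2L^4\Theta\le r\,\Theta^2+C_r\frac{|\nu|^3}m,$$
where we used $\nu^4L^8\lesssim|\nu|^3/m$. By \eqref{Z}, these two bounds control the contribution of $U^c$ to \eqref{en1}.

\step{3} The thick region. In this step constants may depend on $r$. The interval $U$ has length $\simeq1$, and $\psi\simeq1$ on it. By \eqref{GJ} and \eqref{Z}, $\|Q_{xx}\|_{L^2(U)}\lesssim\Theta$. Since $\|Q\|_{L^2(U)}\lesssim1$, interpolation gives $\|Q_x\|_{L^2(U)}\lesssim\Theta^{1/2}$. Thus $\|Z\|_{L^2(U)}\lesssim\Theta^{1/2}$ by \eqref{hGJ}. We also have $\|Z\|_{L^\infty(U)}\lesssim\Theta$ and $\|Y\|_{L^2(U)}\lesssim1$. The contribution of $U$ is therefore at most $C_r\Theta^{3/2}$.

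We now fix $r$ small, and absorb the terms $r\Theta^2$ and $C_r\Theta^{3/2}$ into the left hand side of \eqref{en1}, up to an additive constant.
\end{proof}

\subsection{Proof of Proposition \ref{bootprop}}
By Proposition \ref{mod}, $m\le2m_0$ on $[0,T^*)$, and
$$T^*\le\sum_kd_k\lesssim m_0L_0\ll m_0^{1/2}.$$
Since $\nu$ is bounded, $|\nu|^3\lesssim\nu_k^3+|\nu-\nu_k|^2$. Hence \eqref{m2} and \eqref{sizes} give
$$\int_0^{T^*}\frac{|\nu|^3}m\,dt\lesssim\sum_k\frac{d_k}{m_k}\big(\nu_k^3+\epsilon_k^2\nu_k^2\big)\lesssim\sum_k\frac{L_0}{L_k^3}\lesssim\frac1{L_0}.$$
Proposition \ref{energy} now yields
$$\D(t)+\int_0^t\|R_t\|^2dt'\le C_0+O(L_0^{-1})\le\tfrac32C_0 .$$
Next, $|\pa_tg|\lesssim\Theta$ on $\cB$ by \eqref{Z}, and
$$\frac d{dt}\int_{\cN\cup\cC}R^2=\int_{\cN\cup\cC}\big(2RR_t+R^2Q\big)\lesssim\Theta,$$
because $|R|\lesssim\ell$. Since $\int_0^{T^*}\Theta\,dt\lesssim(T^*)^{1/2}$ is small, the first two bounds in \eqref{boot} are strictly improved as well. By continuity, $T^*=T$. \qed

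\subsection{Proof of Theorem \ref{main}}
Constants may now depend on the solution.

\step{1} The neck closes. By Lemma \ref{geom}, $|\Rm|\lesssim1/m$ on $\cN\cup\cB$. To treat the pole, let
$$\mathsf K(t)=T^{-1/2}+\sup_{S^4\times[0,t]}|\Rm|.$$
For $t\ge T/2$, (C2) gives $|\nabla\Rm|\lesssim\mathsf K^{3/2}$. Every point of $\cC$ lies within distance $2\mathsf K^{-3/2}$ of a point of $\cC$ where $\psi\ge\mathsf K^{-3/2}$, and at such a point $|\Rm|\lesssim\log\mathsf K$. Hence $|\Rm|\lesssim\log\mathsf K$ on $\cC$, and
$$\mathsf K(t)\le\mathsf K(T/2)+C\sup_{[0,t]}m^{-1}+C\log\mathsf K(t).$$
This gives $\mathsf K(t)\lesssim\sup_{[0,t]}m^{-1}\lesssim1/m(t)$. Since $T<\infty$, (C3) shows that $\inf m=0$. Thus every $t_k$ is less than $T$, and $t_k\to T$.

We have also shown that $|\Rm|\lesssim L$ on $\cB\cup\cC$. With \eqref{neck}, this proves the second formula in \eqref{rate}.

\step{2} The rate. By Proposition \ref{mod}, $\kappa_k=\kappa(1+O(\epsilon_k))$ for some $\kappa>0$. Moreover,
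$$T-t_{k+1}=\sum_{j>k}\frac{m_j}{2\nu_j}\big(1+O(\epsilon_j)\big)=\frac{m_{k+1}}{\nu_k}\big(1+O(\epsilon_k)\big).$$
Together with \eqref{m3}, this gives for $t\in I_k$,
$$m(t)=\nu_k(T-t)\big(1+O(\epsilon_k)\big)=\frac{\kappa(T-t)}{L_k^2}\big(1+O(\epsilon_k)\big).$$
Taking logarithms, $L_k=|\log(T-t)|+O(\log L_k)$. The first formula in \eqref{rate} follows.

\step{3} The bubble. We have $\lambda^{-2}g=(\psi/\lambda)^2(dx^2+g_{S^3})$, and $\psi/\lambda\to\cosh x$ locally uniformly by \eqref{neck}. By (C2) and step 1, all covariant derivatives of the curvature of $\lambda^{-2}g$ are bounded. The equation $\psi_{xx}=\psi-\frac16R\psi^3$ then makes the convergence smooth.

The bound $|R|\lesssim\ell$ gives the $L^q$ estimates. On $\cN$ we have $|\Rm|=\sqrt{24}\,m\psi^{-4}+O(\ell)$, and the error has small $L^2$ norm near $\Sigma$. By dominated convergence, the main term carries the energy
$$4\pi^2\cdot24\int_0^\infty\sech^4x\,dx=64\pi^2 .$$
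This proves \eqref{quant}. The existence of prepared data, and the claim on their energy, are proved in Appendix \ref{data}. \qed

\section{Global existence below the threshold}\label{s4}

We prove Theorem \ref{thr}. Step 1 is the blow up procedure of \cite{Bo,S4}, which the symmetry makes elementary. In this section $s$ is again the arclength. By (C3), it suffices to show that the curvature is bounded on $[0,T)$. Suppose that it is not.

\step{1} Rescaling. Choose points $q_i$ and times $t_i\to T$ with
$$\mathsf K_i:=|\Rm|(q_i,t_i)=\sup_{S^4\times[0,t_i]}|\Rm|\to\infty .$$
The solutions $\mathsf K_ig(t_i+\mathsf K_i^{-2}t)$, $t\in[-1,0]$, have $|\Rm|\le1$. By (C2), all derivatives of their curvature are bounded. Their energy drop over $[-1,0]$ tends to zero, since $\F$ is monotone and bounded below. We can therefore choose slices $g_i$, at rescaled times tending to $0$, with $\|h\|_{L^2}\to0$ and $|\Rm|(q_i)\to1$.

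\step{2} The limit. For $g_i$ we have $|1-p^2|\le\psi^2$. So any point with $\psi\le\frac12$ is within distance $1$ of a pole, and $|p|\le1+\psi$. Moreover $|\Rm|\ge\frac12$ on a shell of fixed width around the orbit of $q_i$. The energy bound then shows that $\psi(q_i)$ is bounded.

The flow preserves the volume, so the volume of $g_i$ tends to infinity. Using $\psi_{ss}=-K_1\psi$, a subsequence converges smoothly to a complete nonflat $O(4)$-invariant metric on $\mathbb R^4$ or $\mathbb R\times S^3$. Its ends have infinite volume, and it satisfies $\Delta R=0$ and $R\in L^2$.

In the limit, $\psi^3R_s$ is constant. On $\mathbb R^4$ this constant is zero, and on $\mathbb R\times S^3$ the function $R$ is monotone. In both cases $R\in L^2$ forces $R=0$. By \eqref{ric}, $M$ is constant, and it is nonzero since the limit is not flat. As $K_2=M/\psi^4$ is bounded, $\psi$ is bounded below, so there is no pole. If $M<0$, then $|p|>1$ and $\psi$ would reach zero. Hence $M>0$ and the limit is a Schwarzschild metric, along which $p$ increases from $-1$ to $1$.

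\step{3} The energy. Going from one pole of $g_i$ to the other, $p$ starts at $1$, reaches $-1+o(1)$, returns to $1+o(1)$, and ends at $-1$. By \eqref{ric},
$$R^2\psi^4=36(1-p^2-p_x)^2\ge-144(1-p^2)p_x .$$
Each of the two descents of $p$ thus contributes at least $144\cdot\frac43-o(1)$ to $\int R^2\psi^4dx$. Therefore $\int_{S^4}R^2dV\ge768\pi^2-o(1)$, and \eqref{cgb} gives $\F(g_i)\ge192\pi^2-o(1)$.

Since $\F(g_0)\le192\pi^2$, the energy is constant along the flow. The solution is then stationary, which contradicts the unboundedness of its curvature. \qed

\appendix
\section{Construction of prepared data}\label{data}

Let $\bar g$ be an $O(4)$-invariant metric on $S^4$ whose scalar curvature $\bar R$ equals $-a<0$ at one pole. Near this pole we use $r=\psi$ as a coordinate. By \eqref{ric},
$$\bar g=\frac{dr^2}{1-\bar M/r^2}+r^2g_{S^3},\qquad\bar M(r)=\frac13\int_0^r\bar R\,r'^3dr' .$$
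We choose $r_0$ small so that the following hold. The set $\{\psi\le2r_0\}$ consists of two polar discs, on which $p^2\ge\frac12$. The integral of $\bar R^2\psi^3ds$ over these discs is less than $\eta^2/2$. The remaining region has length greater than $r_0$.

For $m_0$ small, let $\zeta$ be a fixed smooth function of $\log r/\log m_0$, with values in $[0,1]$, such that $\zeta=0$ for $r\le m_0^{7/16}$ and $\zeta=1$ for $r\ge m_0^{3/8}$. With the cutoff $\chi$ of section \ref{s3}, set
$$M_0=\bar M+\chi(r)\Big[m_0-\frac13\int_0^r(1-\zeta)\bar R\,r'^3dr'\Big].$$
On the disc around the chosen pole, we replace $\bar g$ by
$$g_0=\frac{dr^2}{1-M_0/r^2}+r^2g_{S^3},\qquad\sqrt{m_0}\le r\le2r_0 .$$
This agrees with $\bar g$ for $r\ge r_0/2$. For $r\le m_0^{7/16}$ we have $M_0=m_0$, so $g_0$ is exactly Schwarzschild there. For larger $r$, $M_0/r^2=O(m_0^{1/8}+r^2)$, and $1-M_0/r^2$ is bounded away from zero if $r_0$ and $m_0$ are small. Doubling across $r=\sqrt{m_0}$ therefore gives a smooth symmetric metric on $S^4$.

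We take for $\cN$ the modified disc and for $\cC$ the other disc. The scalar curvature $3M_0'/r^3$ equals $\zeta\bar R$ for $r\le r_0/4$, and equals $\bar R+O(m_0)$ in $C^2$ for $r\ge r_0/4$. Hence (P1), (P3) and the bounds on $R$ in (P2) hold, with $C_0$ independent of $m_0$.

It remains to bound $\D$. By \eqref{h}, $h=0$ for $r\le m_0^{7/16}$. On the rest of $\cN$,
$$|h|\lesssim1+\frac{m_0}{r^4}+\frac{\mathbf 1_{\{r\le m_0^{3/8}\}}}{r^2|\log m_0|}.$$
Thus $\D\lesssim1+m_0^{1/4}+|\log m_0|^{-1}$. So $g_0$ is prepared for a fixed $C_0$ and all small $m_0$.

As $m_0\to0$, we have $\int_{S^4}R^2dV\to2\int_{S^4}\bar R^2d\bar V$. By \eqref{cgb},
$$\F(g_0)\to2\F(\bar g)+64\pi^2 .$$
Finally, take $\bar g=e^{2f}g_{S^4}$ with $f=\sigma^2\chi(\sigma/\delta)$, where $\sigma$ is the round distance to a pole and $\delta$ is small. At this pole $\bar R=12-48<0$. Moreover $\bar R$ is bounded uniformly in $\delta$, and $\bar g$ is round outside a ball of radius $\delta$. Hence $\F(\bar g)\to64\pi^2$ as $\delta\to0$, and $\F(g_0)$ can be made arbitrarily close to $192\pi^2$.

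\begin{thebibliography}{99}
\bibitem{BHK} van den Berg, J. B., Hulshof, J., King, J. R.: Formal asymptotics of bubbling in the harmonic map heat flow. {\em SIAM J. Appl. Math.} {\bf 63} (2003)
\bibitem{Bl} Blatt, S.: A singular example for the Willmore flow. {\em Analysis} {\bf 29} (2009)
\bibitem{Bo} Bour, V.: Fourth order curvature flows and geometric applications. arXiv:1012.0342
\bibitem{DPW} D\'avila, J., del Pino, M., Wei, J.: Singularity formation for the two-dimensional harmonic map flow into $S^2$. {\em Invent. Math.} {\bf 219} (2020)
\bibitem{HR} Had\v zi\'c, M., Rapha\"el, P.: On melting and freezing for the 2D radial Stefan problem. {\em J. Eur. Math. Soc.} {\bf 21} (2019)
\bibitem{HV} Herrero, M. A., Vel\'azquez, J. J. L.: On the melting of ice balls. {\em SIAM J. Math. Anal.} {\bf 28} (1997)
\bibitem{Ko} Kotschwar, B.: An energy approach to uniqueness for higher-order geometric flows. {\em J. Geom. Anal.} {\bf 26} (2016)
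\bibitem{KS} Kuwert, E., Sch\"atzle, R.: Removability of point singularities of Willmore surfaces. {\em Ann. of Math.} {\bf 160} (2004)
\bibitem{La} Lai, M.: Normalized Weyl energy and the differential topology of four-manifolds. arXiv:2611.30761
\bibitem{OA} OpenAI: A finite-time singularity of Calabi flow on projective space. Preprint, github.com/openai/math (2026)
\bibitem{RS} Rapha\"el, P., Schweyer, R.: Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow. {\em Comm. Pure Appl. Math.} {\bf 66} (2013)
\bibitem{S1} Streets, J.: The gradient flow of $\int_M|\Rm|^2$. {\em J. Geom. Anal.} {\bf 18} (2008)
\bibitem{S2} Streets, J.: The gradient flow of the $L^2$ curvature energy on surfaces. {\em Int. Math. Res. Not.} (2011)
\bibitem{S3} Streets, J.: The gradient flow of the $L^2$ curvature energy near the round sphere. {\em Adv. Math.} {\bf 231} (2012)
\bibitem{S4} Streets, J.: The long time behavior of fourth order curvature flows. {\em Calc. Var. Partial Differential Equations} {\bf 46} (2013)
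\bibitem{S5} Streets, J.: Collapsing in the $L^2$ curvature flow. {\em Comm. Partial Differential Equations} {\bf 38} (2013)
\bibitem{S6} Streets, J.: A concentration-collapse decomposition for $L^2$ flow singularities. {\em Comm. Pure Appl. Math.} {\bf 69} (2016)
\bibitem{TV} Tian, G., Viaclovsky, J.: Bach-flat asymptotically locally Euclidean metrics. {\em Invent. Math.} {\bf 160} (2005)
\bibitem{Wh} Wheeler, G.: Pinchoff by surface diffusion. arXiv:2608.21882
\end{thebibliography}

\end{document}
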